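\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,slashed}
\usepackage[top=3cm,bottom=3cm,right=2.5cm,left=2.5cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\slashed{D}}
\newcommand{\rd}{{\rm d}}
\newcommand{\gst}{g_{\rm st}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Tw}{\mathcal{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Dimension-sharp stability of the spinorial Sobolev inequality]{Dimension-sharp stability of the spinorial Sobolev inequality on $\Sp^n$}
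\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be the set of optimizers of the spinorial Sobolev inequality on the unit sphere. We prove that for every $n\ge2$
\[
\Big(\int|\D\psi|^{\frac{2n}{n+1}}\Big)^{\frac{n+1}{n}}-\frac n2\omega_n^{1/n}\int\<\D\psi,\psi\>
\ge\frac1{1000\,n}\inf_{\phi\in\M}\Big(\int|\D(\psi-\phi)|^{\frac{2n}{n+1}}\Big)^{\frac{n+1}{n}},
\]
and that the best constant is smaller than $2/n$. This confirms an expectation of Wang and Zhang, who proved the inequality with a non-explicit constant. The same bound holds for a stronger distance, whose square is comparable to the left-hand side. As a by-product, we obtain the Bianchi--Egnell inequality on $\R^n$ with the constant $\frac1{55n}$ for all $n\ge3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The B\"ar--Hijazi--Lott invariant of a closed spin manifold $(M^n,g)$, $n\ge2$, is the infimum of $\lambda_1^+(\D_{\tilde g}){\rm Vol}(M,\tilde g)^{1/n}$ over the conformal class of $g$, where $\lambda_1^+$ is the first positive eigenvalue of the Dirac operator. Ammann \cite{A03} identified it with the infimum of
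\[
J(\psi)=\frac{\big(\int_M|\D\psi|^{p}\,\rd{\rm vol}\big)^{2/p}}{\int_M\<\D\psi,\psi\>\,\rd{\rm vol}},\qquad p\coloneqq\frac{2n}{n+1},
\]
over the spinor fields for which the denominator is positive. On the round sphere $\Sp^n$, of volume $\omega_n$, the inequalities of Hijazi \cite{H86} and B\"ar \cite{B92} show that its value is $\frac n2\omega_n^{1/n}$. Let $\sigma$ be the round \emph{probability} measure and $\|\cdot\|_s$ the norm of $L^s(\sigma)$. The resulting spinorial Sobolev inequality reads
\begin{equation}\label{sob}
\delta(\psi)\coloneqq\|\D\psi\|_p^2-\frac n2\int\<\D\psi,\psi\>\,\rd\sigma\ge0 .
\end{equation}
Its set $\M$ of non-zero optimizers consists of the non-zero $-\frac12$-Killing spinors and their images under orientation preserving conformal transformations \cite{A09}.

Wang and Zhang \cite[Theorem 1.1]{WZ} proved that there is ${\bf c}_S={\bf c}_S(n)>0$ with
\begin{equation}\label{WZ}
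\delta(\psi)\ge{\bf c}_S\,d(\psi)^2,\qquad d(\psi)\coloneqq\inf_{\phi\in\M}\|\D(\psi-\phi)\|_p .
\end{equation}
They use the Riemannian volume, which multiplies both sides by $\omega_n^{2/p}$ and does not change ${\bf c}_S$. Their proof is by compactness and gives no lower bound for ${\bf c}_S$ in any dimension. They expected a sharp version with an explicit constant, like the scalar result of \cite{DEFFL}.

\medskip
{\it How large is the best constant in \eqref{WZ}, and what is the strongest distance to $\M$ that the deficit controls?}
\medskip

Our first result determines the best constant up to a universal factor.

\begin{theorem}\label{thm1}
Let $n\ge2$. Every spinor field $\psi\in W^{1,p}$ on $\Sp^n$ satisfies
\[
\delta(\psi)\ge\frac1{1000\,n}\,d(\psi)^2 .
\]
Moreover, the best constant in \eqref{WZ} is at most $2(2^{1/n}-1)<\frac2n$.
\end{theorem}

If $\|\D\psi\|_p=1$, then $J(\psi)=\frac n2\omega_n^{1/n}(1-\delta(\psi))^{-1}$. Hence we have

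\begin{corollary}
If $\int\<\D\psi,\psi\>\,\rd\sigma>0$, then
\[
J(\psi)-\frac n2\omega_n^{1/n}\ge\frac{\omega_n^{1/n}}{2000}\,\frac{d(\psi)^2}{\|\D\psi\|_p^2}.
\]
\end{corollary}

To answer the second question, put $\m(z)=|z|^{\frac p2-1}z$ and
\[
d_*(\psi)^2\coloneqq\|\D\psi\|_p^{2-p}\inf_{\phi\in\M}\|\m(\D\psi)-\m(\D\phi)\|_2^2 .
\]

\begin{theorem}\label{thm2}
Let $n\ge2$. Every $\psi\in W^{1,p}$ satisfies $d(\psi)\le\frac{n+1}nd_*(\psi)$ and
\[
\frac1{1000\,n}\,d_*(\psi)^2\le\delta(\psi)\le13\,d_*(\psi)^2 .
\]
On the other hand, $\delta/d^2$ is unbounded in every dimension.
\end{theorem}

Thus $d_*$ is strictly stronger than $d$, and up to constants no stronger distance is possible. By conformal invariance, both theorems hold on $\R^n$ with the same constants.

The model for these results is the inequality of Bianchi and Egnell \cite{BE},
\begin{equation}\label{BE}
\int_{\R^n}|\nabla u|^2-S_2^2\Big(\int_{\R^n}|u|^{\frac{2n}{n-2}}\Big)^{\frac{n-2}n}\ge{\bf c}_{BE}\inf_{v\in{\bf M}_2}\int_{\R^n}|\nabla(u-v)|^2,\qquad n\ge3,
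\end{equation}
where $S_2$ is the sharp Sobolev constant and ${\bf M}_2$ is the set of its optimizers. Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} proved that ${\bf c}_{BE}$ can be taken to be an explicit universal multiple of $1/n$. K\"onig \cite{K23,K25} showed that the best constant is smaller than $\frac4{n+4}$ and is attained. The order $1/n$ was then established for the Hardy--Littlewood--Sobolev inequality by Chen, Lu and Tang \cite{CLT}, and very recently for the $W^{1,s}$ stability inequality of Figalli and Zhang \cite{FZ} by Zhou and Zou \cite{ZZ}. These works pass from a local estimate to a global one by rearrangements, which are not available for spinor fields. Remainder terms that combine a quadratic and a non-quadratic behavior, as $d_*^2$ does, appear in \cite{FZ} and in the work of Frank, Peteranderl and Read \cite{FPR}.

Our main step is a quantitative form of the inequalities of Hijazi and B\"ar. For probability densities $\rho,\rho'$ with respect to $\sigma$, let $H(\rho,\rho')=\|\sqrt\rho-\sqrt{\rho'}\|_2$. Let $H(\rho)$ be the infimum of $H(\rho,\rho')$ over the Jacobians $\rho'$ of conformal transformations of $\Sp^n$.

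\begin{theorem}\label{thm3}
Let $V>0$ be smooth with $\|V\|_n=1$, and let $\lambda=\frac2n\lambda_1^+(\D_{V^2\gst})$. Then
\[
\lambda^2-1\ge\frac{3(n-2)}{32n^2}H(V^n)^2\quad(n\ge3),\qquad
\lambda^2-1\ge\min\Big\{\frac{H(V^2)^2}{60},\frac1{500}\Big\}\quad(n=2).
\]
\end{theorem}

We outline the proof. For $n\ge3$ the Hijazi inequality reduces Theorem \ref{thm3} to a scalar problem. A penalized minimization, in the spirit of the selection principle of Cicalese and Leonardi \cite{CL}, replaces $V^2\gst$ by a nearby metric with pinched scalar curvature. The second variation gives this metric a spectral gap. We then combine the gap with Obata's identity \cite{Obata}, written for the Epstein map into hyperbolic space \cite{Ep,EGM}. This step is inspired by Fathi, Indrei and Ledoux \cite{FIL}, who used a Poincar\'e inequality to bound the Gaussian log-Sobolev deficit from below. For $n=2$ we estimate the twistor remainder in B\"ar's inequality instead. That estimate is a relative of the theorem of De Lellis and M\"uller \cite{DM} on nearly umbilical surfaces. Theorem \ref{thm3} controls the length of $\D\psi$. Its direction is recovered by comparing $\D^{-1}$ with a scalar operator that has a positive kernel.

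The argument does not use any earlier stability theorem. As an application it gives a new proof of the main theorem of \cite{DEFFL}, with a numerical constant. We know of no earlier lower bound of this size.

\begin{theorem}\label{thm4}
For every $n\ge3$, \eqref{BE} holds for all $u\in\dot H^1(\R^n)$ with ${\bf c}_{BE}=\frac1{55n}$.
\end{theorem}

The numerical constants above are not optimized. We do not determine the exact value of the best constant in \eqref{WZ}; the corresponding question for \eqref{BE} is also open.

\medskip
\noindent{\it Organization of the paper.}
Section 2 collects the facts we need about the Dirac operator on $\Sp^n$. Section 3 contains the estimates for conformal metrics. Theorem \ref{thm3} is proved in Section 4, Theorems \ref{thm1} and \ref{thm2} in Section 5, and Theorem \ref{thm4} in Section 6.

\section{Preliminaries}

\subsection{Spinor fields and conformal transformations}

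We refer to \cite{Ginoux} for spin geometry. We write $\<\cdot,\cdot\>$ for the real part of the Hermitian metric, and $\Delta={\rm div}\nabla$. Integrals are taken with respect to $\sigma$ unless another measure is specified. Clifford multiplication by a vector is skew-symmetric, and $\D^2=\nabla^*\nabla+\frac14{\rm Scal}$. The twistor operator $\Tw_X\psi=\nabla_X\psi+\frac1nX\cdot\D\psi$ annihilates Killing spinors and satisfies $|\nabla\psi|^2=|\Tw\psi|^2+\frac1n|\D\psi|^2$. For $\bar g=e^{2u}g$, after the usual identification of the spinor bundles,
\begin{equation}\label{conf}
\bar\D\big(e^{-\frac{n-1}2u}\psi\big)=e^{-\frac{n+1}2u}\D\psi,\qquad
\bar\Tw_X\big(e^{u/2}\psi\big)=e^{u/2}\Tw_X\psi .
\end{equation}

Let $(\cdot,\cdot)$ be the Lorentz product of $\R^{1,n+1}$ and $\Hy=\{o=(o_0,o'):(o,o)=-1,\ o_0>0\}$ the hyperbolic space. For $o\in\Hy$ put
\[
\ell_o(x)=o_0-o'\cdot x,\qquad J_o=\ell_o^{-n}.
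\]
The $J_o$ are exactly the Jacobians of the orientation preserving conformal transformations $\Xi$ of $\Sp^n$. Such a $\Xi$ acts on densities by $\rho\mapsto(\det D\Xi)\,\rho\circ\Xi$ and preserves $H$. It acts on spinor fields through \eqref{conf}, preserves $\delta$, $d$ and $d_*$, and transforms $|\D\psi|^p$ as a density. Since $\sqrt{J_o}\rightharpoonup0$ in $L^2$ as $o\to\infty$, the infimum defining $H(\rho)$ is attained. So after a conformal transformation we may assume $H(\rho)=H(\rho,1)$. Note that $H(\rho)^2\le2$.

\subsection{Eigenvalues of the Dirac operator}

For $n\ge3$ put $q=\frac{2n}{n-2}$ and
\[
E(u)=\int u^2+\frac4{n(n-2)}\int|\nabla u|^2 .
\]
The sharp Sobolev inequality states that $E(u)\ge\|u\|_q^2$. Hence, for smooth $V>0$ with $\|V\|_n=1$,
\[
\Lambda(V)\coloneqq\inf_{u\ne0}\frac{E(u)}{\int V^2u^2}\ge1 .
\]
The number $n(n-1)\Lambda(V)$ is the first eigenvalue of the conformal Laplacian of $V^2\gst$. If $\frac n2\lambda$ is any eigenvalue of $\D_{V^2\gst}$, the inequalities of Hijazi \cite{H86} and B\"ar \cite{B92} state that
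\begin{equation}\label{hijazi}
\lambda^2\ge\Lambda(V)\quad(n\ge3),\qquad\lambda^2\ge1\quad(n=2).
\end{equation}
By \eqref{conf}, these $\lambda$ are the reciprocals of the eigenvalues of the compact self-adjoint operator $\frac n2V^{1/2}\D^{-1}V^{1/2}$.

Let $\varphi$ be a smooth nowhere vanishing spinor field with $\|\varphi\|_p=1$, and take $V=|\varphi|^{2/(n+1)}$. Then $V^n=V^{-1}|\varphi|^2=|\varphi|^p$. With $\lambda$ as in Theorem \ref{thm3}, we obtain
\begin{equation}\label{BS}
\frac n2\int\<\varphi,\D^{-1}\varphi\>\le\frac1\lambda .
\end{equation}
Such fields $\varphi$ are dense in the unit sphere of $L^p$, because the real rank of the spinor bundle exceeds $n$. Since \eqref{hijazi} also covers negative eigenvalues, the same argument gives
\begin{equation}\label{twosided}
\frac n2\Big|\int\<\varphi,\D^{-1}\varphi\>\Big|\le\|\varphi\|_p^2,\qquad\forall\,\varphi\in L^p .
\end{equation}

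\subsection{Eigenspinors on \texorpdfstring{$\Sp^n$}{Sn}}

The space $E_0$ of $-\frac12$-Killing spinors trivializes the spinor bundle isometrically. We regard spinor fields as maps $\Sp^n\to E_0$, so that the elements of $E_0$ are the constants. Let $P_k$ be the space of spherical harmonics of degree $k$. For $k\ge1$ one has $P_k\otimes E_0=E_k\oplus E_{-k}$, where $\D=\frac n2+k$ on $E_k$ and $\D=-(\frac n2+k-1)$ on $E_{-k}$; see \cite{B96} and \cite[Section 2.3]{WZ}. The space $E_{-1}$ consists of the $\frac12$-Killing spinors.

Define operators on functions, and componentwise on spinor fields, by
\[
A|_{P_k}=\frac{n-1}{n-1+2k},\qquad K|_{P_k}=\frac n{n+2k}.
\]
A case of the sharp Hardy--Littlewood--Sobolev inequality \cite{Lieb,Beckner} is
\begin{equation}\label{HLS}
\int uAu\le\|u\|_p^2 .
\end{equation}

\begin{lemma}\label{lemK}
The operator $K$ has a positive kernel, and $K1=1$. For smooth spinor fields $\varphi$ and continuous functions $u$ we have
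\[
\frac n2\int\<\varphi,\D^{-1}\varphi\>\le\int\<\varphi,K\varphi\>,\qquad
\int(1+u)K(1+u)\le\|1+u\|_p^2+\frac{\|u\|_p^2}{n-1}.
\]
\end{lemma}

\begin{proof}
We have $K=\frac n2\int_0^1t^{n/2-1}Q_t\,\rd t$, where $Q_t$ is the Poisson operator, which acts as $t^k$ on $P_k$. So the kernel is positive. The first inequality follows from the decomposition of $P_k\otimes E_0$. For the second, note that $K-A$ annihilates constants and $K-A\le\frac1{n-1}A$, and apply \eqref{HLS} twice.
\end{proof}

\section{Estimates for conformal metrics}

In this section $n\ge3$. In Lemma \ref{lemE} and Proposition \ref{propG}, $\bar g=h^2\gst$ is a smooth metric with scalar curvature $n(n-1)(1+r)$ and normalized volume measure $\mu$. In these two statements and their proofs, all derivatives and norms refer to $\bar g$ and all integrals to $\mu$.

The first lemma is classical in substance \cite{Obata,Ep,EGM}. We prove it in the form we need.

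\begin{lemma}\label{lemE}
There is a smooth map $Y:\Sp^n\to\Hy$ such that, for every $o\in\Hy$, the functions $f=h\ell_o$ and $C=\cosh\dist(Y,o)$ satisfy
\begin{equation}\label{fC}
C=\frac{1+f^2+|\nabla f|^2}{2f},\qquad\Delta f=n(C-f)-\frac n2rf,
\end{equation}
and
\begin{equation}\label{obata}
\int f|\rd Y|^2=\frac{n(n-1)}2\int r(f-C)+\frac{n^2}4\int fr^2 .
\end{equation}
\end{lemma}

\begin{proof}
The map $X(x)=h(x)(1,x)$ is an isometric immersion of $\bar g$ into the light cone of $\R^{1,n+1}$. Its normal bundle is a bundle of Lorentzian planes containing the null vector $X$. Let $Y$ be the unique normal field with $(Y,Y)=(Y,X)=-1$. It takes values in $\Hy$.

The differential $\rd Y$ is orthogonal to $X$ and $Y$. Hence $\rd Y=-\rd X\circ B$ with the symmetric tensor $B=(Y,\nabla^2X)$, and $|\rd Y|=|B|$. Since $\nabla^2X$ is normal and $(X,\nabla^2X)=-\bar g$,
\begin{equation}\label{hessX}
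\nabla^2X=-BX+\bar g\,(Y-X).
\end{equation}
The Gauss equation gives ${\rm Scal}=n(n-1)+2(n-1)\tr B$, that is, $\tr B=\frac n2r$. The symmetry of $\nabla^2Y$ shows that $\nabla B$ is totally symmetric, so ${\rm div}B=\rd\tr B$.

We have $f=-(X,o)$ and $C=-(Y,o)$, and therefore $o=-\rd X(\nabla f)+(C-f)X+fY$. The relation $(o,o)=-1$ is the first identity in \eqref{fC}. By \eqref{hessX}, $\nabla^2f=-fB+(C-f)\bar g$, and the trace of this is the second. Finally, two integrations by parts give
\[
\int f|B|^2=-\int\<B,\nabla^2f\>+\int(C-f)\tr B=\frac n2\int r\,(C-f-\Delta f).
\]
Inserting the formula for $\Delta f$ proves \eqref{obata}.
\end{proof}

\begin{proposition}\label{propG}
Assume that $\int r=0$, that $-\frac3{8n}\le r\le\frac3{2n}$, and that
\begin{equation}\label{gap}
\int|\nabla u|^2\ge n\int\Big(\frac79+r\Big)u^2\qquad\text{whenever }\int u=0 .
\end{equation}
Then there is $o\in\Hy$ such that $f=h\ell_o$ satisfies
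\[
\Big(\int f\Big)^{-1}\ge1-\frac{32}9\,n\int r^2 .
\]
\end{proposition}

\begin{proof}
{\it Step 1. Choice of $o$.} The vector field $o\mapsto\int\sqrt{h\ell_o}\,\exp_o^{-1}Y$ on $\Hy$ is continuous. It points inward on the boundary of any ball that contains $Y(\Sp^n)$ in its interior. By Brouwer's theorem it has a zero $o$, which we fix. Put $Z=\exp_o^{-1}Y:\Sp^n\to T_o\Hy$. Then $\int\sqrt f\,Z=0$. Since $\exp_o^{-1}$ is $1$-Lipschitz and $t\ge2\tanh\frac t2$ for $t\ge0$,
\begin{equation}\label{Z}
|\rd Z|\le|\rd Y|,\qquad|Z|^2\ge4\,\frac{C-1}{C+1}.
\end{equation}

{\it Step 2. A lower bound for \eqref{obata}.} Apply \eqref{gap} to the components of $\sqrt f\,Z$:
\[
\int f|\rd Z|^2=\int|\rd(\sqrt f\,Z)|^2+\int|Z|^2\sqrt f\,\Delta\sqrt f\ge\int W|Z|^2,
\]
where $W=\sqrt f\,\Delta\sqrt f+n(\frac79+r)f$. By \eqref{fC},
\[
W=\frac{n-1}2C+\Big(\frac{5n}{18}+\frac{3nr}4\Big)f+\frac14\Big(f+\frac1f\Big)\ge\frac{n-1}2\Big(C+\frac f2\Big),
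\]
because $\frac{5n}{18}-\frac9{32}\ge\frac{n-1}4$. Also $\frac13C+\frac12f\ge\frac1{6f}+\frac{2f}3\ge\frac23$, so that $W\ge\frac{n-1}3(C+1)$. Together with \eqref{Z} this gives
\begin{equation}\label{lower}
\int f|\rd Y|^2\ge\frac43(n-1)M,\qquad M\coloneqq\int(C-1).
\end{equation}

{\it Step 3. An upper bound for \eqref{obata}.} Put
\[
s=\int\sqrt f,\qquad \eta=\sqrt f-s,\qquad b^2=ns^2\int r^2,\qquad z^2=n\int\eta^2,
\]
with $b,z\ge0$. We have $\frac79+r\ge\frac{47}{72}$, and \eqref{fC} gives $|\nabla\sqrt f|^2\le\frac12(C-1)$. Thus \eqref{gap} yields $z^2\le\frac{36}{47}M$, and $z\le0.9\sqrt M$. Since $\int rf=2s\int r\eta+\int r\eta^2$,
\begin{equation}\label{rf}
-\frac{2bz}n-\frac{3z^2}{8n^2}\le\int rf\le\frac{2bz}n+\frac{3z^2}{2n^2}.
\end{equation}
Moreover $n\int fr^2\le(b+\frac3{2n}z)^2$, and $-\int rC=-\int r(C-1)\le\frac3{8n}M$. Insert these bounds and \eqref{lower} in \eqref{obata}, divide by $n-1$, and use $n\ge3$. We get
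\[
\frac43M\le\frac3{16}M+bz+\frac{z^2}4+\frac38\Big(b+\frac z2\Big)^2
=\frac3{16}M+\frac38b^2+\frac{11}8bz+\frac{11}{32}z^2 .
\]
Hence $0.86M\le0.375\,b^2+1.24\,b\sqrt M$. It follows that $\sqrt M\le1.7\,b$ and $z\le1.53\,b$.

{\it Step 4. Conclusion.} Integrating the equation for $\Delta f$ gives $\int f=1+M-\frac12\int rf$. By \eqref{rf} and $s^2\le\int f$,
\[
\int f-1\le M+\frac{bz}3+\frac{z^2}{48}\le3.45\,b^2\le\frac{32}9\,n\int r^2\int f .\qedhere
\]
\end{proof}

We return to the measure $\sigma$ and prove the scalar estimate.

\begin{proposition}\label{propS}
For smooth $V>0$ with $\|V\|_n=1$ we have
\[
\Lambda(V)-1\ge\frac{3(n-2)}{32n^2}H(V^n)^2 .
\]
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda(V)$, $\rho_0=V^n$ and $\tau=\frac{3(n-2)}{8n^2}=\frac3{4qn}$. The claim is $\Lambda-1\ge\frac\tau4H(\rho_0)^2$, so we may assume $\Lambda<1+\frac\tau2$. For $\rho\ge0$ put
\[
T(\rho)=2-4\int\frac{\rho\rho_0}{\rho+\rho_0}.
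\]
If $\int\rho=1$, then $T(\rho)=\int\frac{(\rho-\rho_0)^2}{\rho+\rho_0}$, and so $H(\rho,\rho_0)^2\le T(\rho)\le2H(\rho,\rho_0)^2$ and $T(\rho)\le2$. Consider
\[
\iota=\inf\big\{E(v)+\tau T(v^q)\;:\;v\in H^1(\Sp^n),\ v\ge0,\ \|v\|_q=1\big\}.
\]

{\it Step 1. We have $\iota\le\Lambda$.} Let $u>0$ attain $\Lambda$, with $\|u\|_q=1$, and put $\rho_1=u^q$. For $0\le\alpha\le\frac12$ and $x,y\ge0$ we have $x^\alpha y^{1-\alpha}\le2\alpha\sqrt{xy}+(1-2\alpha)y$. Take $\alpha=\min\{\frac2n,1-\frac2n\}$, which is at least $2\tau$. Then
\[
E(u)=\Lambda\int\rho_0^{2/n}\rho_1^{1-2/n}\le\Lambda\big(1-\alpha H(\rho_0,\rho_1)^2\big)\le\Lambda-\tau T(\rho_1).
\]

{\it Step 2. The infimum is attained.} Let a minimizing sequence converge to $v$ weakly in $H^1$ and almost everywhere. Put $t=\int v^q\le1$ and $a=2/q$. The term $T$ converges by dominated convergence. The Brezis--Lieb lemma \cite{BL} and the Sobolev inequality give
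\begin{equation}\label{BLi}
1+\frac\tau2>\iota\ge E(v)+(1-t)^a+\tau T(v^q).
\end{equation}
Since $E(v)+(1-t)^a\ge t^a+(1-t)^a\ge1$, we have $T(v^q)<\frac12$. Jensen's inequality gives $T(v^q)\ge2-\frac{4t}{1+t}\ge0$, and so $t>\frac12$.

Suppose that $t<1$. As $T$ is non-increasing, the competitor $t^{-1/q}v$ shows $\iota\le t^{-a}E(v)+\tau T(v^q)$. With \eqref{BLi} this gives $(1-t)^a\le(t^{-a}-1)E(v)$, and hence
\[
E(v)+(1-t)^a\ge\frac{(1-t)^a}{1-t^a}\ge(1-t)^{-2/n}>2^{2/n}>1+\frac\tau2 .
\]
This contradicts \eqref{BLi}. Thus $t=1$ and $v$ is a minimizer. Put
\[
\rho=v^q,\qquad T=T(\rho),\qquad E_v=E(v)\ge1,\qquad m=\frac{\rho_0}{\rho+\rho_0}\in[0,1].
\]
By Step 1,
\begin{equation}\label{Tbound}
\tau T\le\Lambda-1 .
\end{equation}

{\it Step 3. The first variation.} For some constant $c$,
\[
v-\frac4{n(n-2)}\Delta v=Rv^{q-1},\qquad R=c+\frac3{2n}m^2 .
\]
Since $R$ is bounded, $v$ is bounded by the regularity argument of Trudinger \cite{Tr}. It is then positive by the maximum principle and smooth by elliptic regularity. The metric $g_1=v^{4/(n-2)}\gst$ has scalar curvature $n(n-1)R$ and normalized volume measure $\mu=\rho\,\sigma$, and $\int R\,\rd\mu=E_v$. Therefore $\bar g=E_v\,g_1$ has scalar curvature $n(n-1)(1+r)$ with
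\[
r=\frac3{2nE_v}\Big(m^2-\int m^2\,\rd\mu\Big).
\]
From $m^2\rho\le\frac14\rho_0$ we get $\int m^2\,\rd\mu\le\frac14$, and so $-\frac3{8n}\le r\le\frac3{2n}$. Next, $\rho=(1-m)(\rho+\rho_0)$ and $(2m+1)^2(1-m)\le2$ on $[0,1]$. Hence
\begin{equation}\label{rL2}
n\int r^2\,\rd\mu\le\frac9{4n}\int\Big(m^2-\frac14\Big)^2\rho
\le\frac9{32n}\int(2m-1)^2(\rho+\rho_0)=\frac{9T}{32n}.
\end{equation}

{\it Step 4. The second variation.} Let $u$ be smooth with $\int u\,\rd\mu=0$. The functions $v(1+tu)^{1/q}$ are admissible for small $|t|$. Conformal covariance gives
\[
E(vw)=\int\Big(Rw^2+\frac4{n(n-2)}|\nabla w|_{g_1}^2\Big)\rd\mu .
\]
So the coefficient of $t^2$ in the penalized functional is
\[
\int\Big(\frac4{n(n-2)q^2}|\nabla u|_{g_1}^2-\frac2{nq}Ru^2+4\tau m^2(1-m)u^2\Big)\rd\mu\ge0 .
\]
Multiply by $\frac12n^2q$ and use $m^2(1-m)\le\frac4{27}$. This gives
\[
\int|\nabla u|_{g_1}^2\,\rd\mu\ge n\int\Big(R-\frac29\Big)u^2\,\rd\mu .
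\]
After division by $E_v\ge1$, this implies \eqref{gap} for $\bar g$.

{\it Step 5. Conclusion.} We apply Proposition \ref{propG} with $h=E_v^{1/2}\rho^{1/n}$. By \eqref{rL2}, there is $o$ such that $f=h\ell_o$ satisfies $(\int f\,\rd\mu)^{-1}\ge1-T/n$. Since $J_o/\rho=E_v^{n/2}f^{-n}\ge f^{-n}$, the inequalities of Jensen and Bernoulli give
\[
\int\sqrt{\rho J_o}\ge\int f^{-n/2}\,\rd\mu\ge\Big(1-\frac Tn\Big)^{n/2}\ge1-\frac T2 .
\]
Thus $H(\rho,J_o)^2\le T$, and $H(\rho_0)\le H(\rho_0,\rho)+H(\rho,J_o)\le2\sqrt T$. Now \eqref{Tbound} proves the claim.
\end{proof}

\section{Stability of the first Dirac eigenvalue}

For $n\ge3$, Theorem \ref{thm3} follows from \eqref{hijazi} and Proposition \ref{propS}. In the rest of this section $n=2$. We begin with a linear estimate.

\begin{lemma}\label{lemP}
Let $\zeta$ be a smooth spinor field on $\Sp^2$ that is $L^2$-orthogonal to $E_0\oplus E_{-1}$, and put $y=(\int\<|\D|\zeta,\zeta\>)^{1/2}$. Then
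\[
2\|\zeta\|_2^2\le y^2,\qquad\|\zeta\|_4^2\le2y^2,\qquad y^2\le4\|\Tw\zeta\|_{4/3}^2 .
\]
\end{lemma}

\begin{proof}
Write $\zeta=\sum_{k\ge2}\zeta_k$ with $\D^2\zeta_k=k^2\zeta_k$. The first inequality is then clear.

On a Hermitian bundle with a metric connection, $|e^{-t\nabla^*\nabla}F|\le e^{t\Delta}|F|$; see \cite{HSU}. Put $S=(\nabla^*\nabla+\frac14)^{1/2}$. By subordination, $|S^{-1}F|\le(-\Delta+\frac14)^{-1/2}|F|=2A|F|$. Hence \eqref{HLS} and duality give
\begin{equation}\label{dia}
\int\<F,S^{-1}F\>\le2\|F\|_{4/3}^2,\qquad\|F\|_4^2\le2\int\<F,SF\>.
\end{equation}
On spinor fields $S^2=\D^2-\frac14$, and the second inequality of the lemma follows.

On the homogeneous line bundle of weight $s$ over $\Sp^2={\rm SU}(2)/{\rm U}(1)$ one has $\nabla^*\nabla={\rm Cas}-s^2$, where ${\rm Cas}$ is the Casimir operator. The spinor bundle has weights $\pm\frac12$, so $\D^2={\rm Cas}+\frac14$. The operator $\Tw$ is equivariant and takes values in the kernel of Clifford multiplication, which has weights $\pm\frac32$. Therefore $S^2\Tw\zeta_k=(k^2-\frac94)\Tw\zeta_k$. The Schr\"odinger--Lichnerowicz formula gives $\Tw^*\Tw=\frac12(\D^2-1)$. Now \eqref{dia} with $F=\Tw\zeta$ yields
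\[
\sum_{k\ge2}\frac{k^2-1}{\sqrt{k^2-9/4}}\|\zeta_k\|_2^2\le4\|\Tw\zeta\|_{4/3}^2 .
\]
The coefficient on the left is at least $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} for $n=2$]
Put $\eps=\lambda^2-1\ge0$. We assume $\eps\le\frac1{500}$ and show that $H(V^2)^2\le60\eps$. Take $\psi\not\equiv0$ with $\D\psi=\lambda V\psi$.

{\it Step 1. The twistor remainder.} Where $\psi\ne0$, set
\[
u=\log|\psi|^2,\qquad\chi=e^{-u}\psi,\qquad a=|\Tw\chi|/|\chi| .
\]
By \eqref{conf}, in the metric $\bar g=e^{2u}\gst$ the unit spinor $\bar\psi=e^{-u/2}\psi$ satisfies $\bar\D\bar\psi=\lambda Ve^{-u}\bar\psi$ and $|\bar\Tw\bar\psi|_{\bar g}=e^{-u}a$. Apply the Schr\"odinger--Lichnerowicz formula to $|\bar\psi|^2=1$. It shows that the Gauss curvature of $\bar g$ is $e^{-2u}(\lambda^2V^2-2a^2)$. Thus
\begin{equation}\label{gauss}
\Delta u=1-\lambda^2V^2+2a^2 .
\end{equation}

The field $\psi$ has no zeros. Indeed, suppose that $\psi(x_0)=0$, and let $u_0$ solve $\Delta u_0=\lambda^2(V^2-1)$. Since $|\psi|^2=O(1-x\cdot x_0)$, the function $u+u_0-\frac12\log(1-x\cdot x_0)$ tends to $-\infty$ at every zero of $\psi$. So it has a maximum at a point where it is smooth. But its Laplacian there is at least $\frac12-\eps>0$, a contradiction.

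Integrating \eqref{gauss}, we obtain $\|a\|_2^2=\frac\eps2$. Put $w=|\chi|^2$ and let $\nu=e_1\cdot e_2$ be the volume element. From $\D\chi=\lambda V\chi-\rd u\cdot\chi$ we get
\begin{equation}\label{Dchi}
\<\D\chi,\chi\>=\lambda Vw,\qquad\<\D\chi,\nu\cdot\chi\>=0 .
\end{equation}

{\it Step 2. Normalization.} A conformal transformation of $(V,\psi)$ replaces $\int w$ by $\int w\ell_o^{-3}$, and every $o\in\Hy$ occurs. This integral tends to infinity with $o$, because $w$ has a positive lower bound and $\int\ell_o^{-3}=o_0$. We choose a transformation that minimizes it and then rescale $\psi$. Thus we may assume
\[
\int w=1,\qquad\int x\,w=0 .
\]

Decompose $\chi=\xi_++\xi_-+\zeta$ with $\xi_+\in E_0$, $\xi_-\in E_{-1}$ and $\zeta$ as in Lemma \ref{lemP}. The lengths $\alpha_\pm=|\xi_\pm|$ are constant, and $\alpha_+^2+\alpha_-^2+\|\zeta\|_2^2=1$. The Killing equations show that $\<\xi_+,\xi_-\>=b\cdot x$ for some $b\in\R^3$, that its derivative along $X$ is $-\<X\cdot\xi_+,\xi_-\>$, and that $c=\<\nu\cdot\xi_+,\xi_-\>$ is constant. The spinors $\xi_+$, $e_1\cdot\xi_+$, $e_2\cdot\xi_+$, $\nu\cdot\xi_+$ are orthogonal, and the fiber has real dimension $4$. Hence
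\begin{equation}\label{bc}
\alpha_+^2\alpha_-^2=|b|^2+c^2 .
\end{equation}

{\it Step 3. Estimates.} We have
\[
w=\alpha_+^2+\alpha_-^2+2b\cdot x+G,\qquad G=2\<\xi_++\xi_-,\zeta\>+|\zeta|^2 .
\]
Put $N=\|w-1\|_2$. Since $w-1$ is orthogonal to the affine functions, Lemma \ref{lemP} gives
\begin{equation}\label{N}
N\le\|G\|_2\le\sqrt2(\alpha_++\alpha_-)y+2y^2\le2y+2y^2 .
\end{equation}
Since $\Tw\zeta=\Tw\chi$, the same lemma gives
\[
y^2\le4\|a\|_2^2\|\chi\|_4^2=2\eps\sqrt{1+N^2}.
\]
In particular $250y^2\le1+2y+2y^2$. Therefore $y\le0.07$, $N\le0.15$ and $y^2\le2.03\,\eps$.

Let $e$ be a unit vector parallel to $b$. Then $\|(e\cdot x)(\xi_++\xi_-)\|_2^2=\frac13(\alpha_+^2+\alpha_-^2)\le\frac13$, and $\int(e\cdot x)w=0$ gives
\[
\frac23|b|=\Big|\int(e\cdot x)G\Big|\le\sqrt{\frac23}\,y+\frac{y^2}2 .
\]
So $|b|\le1.278\,y$. The element $\nu$ anticommutes with $\D$. Hence the second identity in \eqref{Dchi} integrates to $2c=\int\<\D\zeta,\nu\cdot\zeta\>$, and $|c|\le\frac12y^2$. By \eqref{bc},
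\[
\alpha_+^2\alpha_-^2\le1.64\,y^2\le0.0081 .
\]
As $\alpha_+^2+\alpha_-^2\ge0.9975$, it follows that $|\alpha_+^2-\alpha_-^2|\ge0.98$. The first identity in \eqref{Dchi} gives
\[
0<\lambda\int Vw=\alpha_+^2-\alpha_-^2+\int\<\D\zeta,\zeta\>,
\]
and the last term is at most $y^2$ in absolute value. Hence $\alpha_+^2\ge0.988$ and $\alpha_-^2\le1.66\,y^2$. Consequently
\[
\lambda\int Vw\ge1-2\alpha_-^2-\|\zeta\|_2^2-y^2\ge1-4.82\,y^2\ge1-9.8\,\eps,
\]
and $\int Vw\ge1-10.3\,\eps$. Also $\alpha_++\alpha_-\le1.1$, so \eqref{N} improves to $N\le1.7\,y$, and $N^2\le5.9\,\eps$. Thus
\[
\|V-w\|_2^2=2+N^2-2\int Vw\le26.5\,\eps .
\]
Finally, $H(V^2)\le\|V-1\|_2\le(\sqrt{26.5}+\sqrt{5.9})\sqrt\eps\le\sqrt{60\eps}$.
\end{proof}

\section{Stability of the spinorial Sobolev inequality}

Throughout this section $\beta=\frac2p=1+\frac1n$ and $\varphi=\D\psi$. By homogeneity we take $\|\varphi\|_p=1$ unless stated otherwise, and we put $\rho=|\varphi|^p$.

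\subsection{The lower bounds}

The next proposition recovers the direction of $\varphi$ from its length.

\begin{proposition}\label{propD}
Let $\varphi$ be smooth and nowhere vanishing, and let $H=H(\rho,1)$. Then
\[
\max\{d(\psi),d_*(\psi)\}\le\beta H+\Big(\frac{n+2}2\delta(\psi)+\kappa_nH^2\Big)^{1/2},
\]
where $\kappa_2=\frac{21}4$ and $\kappa_n=\frac{5(n+1)(n+2)}{4n^2}\le\frac{25}9$ for $n\ge3$.
\end{proposition}

\begin{proof}
Put $y=\sqrt\rho$, so that $|\varphi|=y^\beta$. Let $H_\pm=\|(y-1)_\pm\|_2$, so that $H^2=H_+^2+H_-^2$. Define
\[
u=(|\varphi|-1)_+,\qquad\varphi_1=\min\{|\varphi|,1\}\frac\varphi{|\varphi|},\qquad
\xi=\int\varphi_1\in E_0,\qquad\Theta=\|\varphi_1-\xi\|_2 .
\]
Then $|\varphi-\varphi_1|=u\le\beta y^{1/n}(y-1)_+$. Since $\frac1p=\frac12+\frac1{2n}$ and $\|y\|_2=1$, H\"older's inequality gives $\|u\|_p\le\beta H_+$. We will also use the convexity inequality
\begin{equation}\label{conv}
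0\le t-t^{1+\alpha}\le\alpha(1-t),\qquad0\le t\le1,\ \alpha>0 .
\end{equation}
It shows that $|\m(\varphi)-\varphi_1|\le|y-1|$. The spinor $\xi$ lies in the closures of both $\D\M$ and $\m(\D\M)$. Hence
\[
\max\{d(\psi),d_*(\psi)\}\le\beta H+\Theta,
\]
and it remains to estimate $\Theta$.

Since $K$ has a positive kernel, $|K\varphi_1|\le1$ and $|K(\varphi-\varphi_1)|\le Ku$. Lemma \ref{lemK} gives
\begin{align}
1-\delta(\psi)&\le\int\<\varphi,K\varphi\>\le\int\<\varphi_1,K\varphi_1\>+2\int u+\int uKu\notag\\
&=\int\<\varphi_1,K\varphi_1\>+\int(1+u)K(1+u)-1\notag\\
&\le\|\varphi_1\|_2^2-\frac2{n+2}\Theta^2+\|1+u\|_p^2+\frac{\beta^2}{n-1}H_+^2-1 .\label{split}
\end{align}
In the last line we used that $K\le\frac n{n+2}$ on the orthogonal complement of the constants.

Let $s=\int(\rho-1)_+=\int(1-\rho)_+$. Then $s=\frac12\int|y-1|(y+1)\le H$, and
\[
\|1+u\|_p^2=(1+s)^\beta\le1+\beta s+\frac\beta{2n}H^2 .
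\]
For $0\le t\le1$ we have
\[
t^{2\beta}-1-\beta(t^2-1)\le\frac{2\beta}n(1-t)^2 .
\]
Indeed, the left-hand side vanishes at $t=1$, and by \eqref{conv} its derivative has absolute value $2\beta(t-t^{1+2/n})\le\frac{4\beta}n(1-t)$. Taking $t=\min\{y,1\}$ and integrating, we find
\[
\|\varphi_1\|_2^2\le1-\beta s+\frac{2\beta}nH_-^2 .
\]
The terms $\pm\beta s$ cancel in \eqref{split}, and we obtain
\[
\frac2{n+2}\Theta^2\le\delta(\psi)+\Big(\frac\beta{2n}+\max\Big\{\frac{2\beta}n,\frac{\beta^2}{n-1}\Big\}\Big)H^2 .
\]
The maximum equals $\frac94$ for $n=2$ and $\frac{2\beta}n$ for $n\ge3$. This gives the stated values of $\kappa_n$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{thm1} and \ref{thm2}]
Write $\delta=\delta(\psi)$. We must show that $\max\{d,d_*\}^2\le1000\,n\delta$. All three quantities are continuous on $W^{1,p}$, so we may assume that $\varphi$ is smooth and nowhere vanishing. After a conformal transformation, $H=H(\rho,1)=H(\rho)$. Since $0\in\overline\M$, we have $d,d_*\le1$. So we may also assume $\delta\le\frac1{1000n}$.

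Let $\lambda$ correspond to $V=\rho^{1/n}$. By \eqref{BS},
\[
\lambda^2-1\le(1-\delta)^{-2}-1\le2.003\,\delta<\frac1{500}.
\]
If $n\ge3$, then $\frac{32n^2}{3(n-2)}\le32n$, and Theorem \ref{thm3} gives $H^2\le65\,n\delta$. By Proposition \ref{propD},
\[
\max\{d,d_*\}^2\le\Big(\frac43\sqrt{65}+\sqrt{182}\Big)^2n\delta\le600\,n\delta .
\]
If $n=2$, Theorem \ref{thm3} gives $H^2\le121\,\delta$, and
\[
\max\{d,d_*\}^2\le\Big(\frac{33}2+\sqrt{638}\Big)^2\delta\le2000\,\delta .\qedhere
\]
\end{proof}

\begin{remark}
As $n\to\infty$, the same proof gives $H^2\le(\frac{64}3+o(1))n\delta$ for $\delta\le\frac1{100n}$, and $\kappa_n\to\frac54$. Since $(\sqrt{64/3}+\sqrt{163/6})^2<97$, the constant $\frac1{1000n}$ can be replaced by $\frac1{100n}$ for all large $n$.
\end{remark}

\subsection{Optimality}

\begin{proof}[End of the proofs of Theorems \ref{thm1} and \ref{thm2}]
{\it Comparison of the distances.} The inverse of $\m$ is $z\mapsto|z|^{1/n}z$, and its differential has norm $\beta|z|^{1/n}$. Integrating along segments and using H\"older's inequality, we get
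\begin{equation}\label{mazur}
\|\varphi-\varphi'\|_p\le\beta\|\m(\varphi)-\m(\varphi')\|_2\qquad\text{if }\|\varphi\|_p,\|\varphi'\|_p\le1 .
\end{equation}
The set $\m(\D\M)\cup\{0\}$ is a union of lines through $0$ in $L^2$, and $\m(\varphi)$ is a unit vector. So the infimum defining $d_*$ may be restricted to $\|\D\phi\|_p\le1$, and \eqref{mazur} gives $d\le\beta d_*$.

{\it The upper bound for $\delta$.} For the same reason, the squared distance from $\m(\varphi)$ to the unit vectors of $\m(\D\M)$ is at most $2d_*^2$. By conformal invariance, it therefore suffices to prove that $\delta\le\frac{25}4\|\m(\varphi)-\xi\|_2^2$ for every $\xi\in E_0$ with $|\xi|=1$. Since $\frac n2\D^{-1}\xi=\xi$, \eqref{twosided} gives
\[
\delta=2-2\int\<\varphi,\xi\>-\frac n2\int\<\varphi-\xi,\D^{-1}(\varphi-\xi)\>
\le2\Big(1-\int\<\varphi,\xi\>\Big)+\|\varphi-\xi\|_p^2 .
\]
Put $y=\sqrt\rho$ and write $\<\varphi,\xi\>=t|\varphi|$ with $|t|\le1$. Since $\int y^2=1$ and $\int y^{1-1/n}\le1$,
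\[
1-\int\<\varphi,\xi\>\le\int\Big(y^2+1-\big(y^{1+1/n}+y^{1-1/n}\big)t\Big).
\]
We have $2y\le y^{1+1/n}+y^{1-1/n}\le y^2+1$. Considering the two signs of $t$ separately, we see that the integrand is at most $2(y^2+1-2yt)=2|\m(\varphi)-\xi|^2$. With \eqref{mazur} and $\beta^2\le\frac94$, the claim follows.

{\it Two bubbles.} The last two assertions follow from a two-bubble configuration, as in the scalar case \cite{K25}. Fix $\xi\in E_0$ with $|\xi|=1$. Choose $\xi_j\in\D\M$ with $|\xi_j|^p=J_{o_j}$, where $o_j\to\infty$ along a ray. Then $\xi_j\to0$ almost everywhere and weakly in $L^p$. For $t>0$ let $\psi_j=\D^{-1}(\xi+t\xi_j)$. By the Brezis--Lieb lemma,
\[
\delta(\psi_j)\to(1+t^p)^{2/p}-1-t^2 .
\]
For small $t$ this limit is of order $t^p$, while $d(\psi_j)^2\le t^2$. Hence $\delta/d^2$ is unbounded.

Now let $t=1$, so that $\delta(\psi_j)\to2(2^{1/n}-1)$. We claim that $\liminf d(\psi_j)\ge1$. Let $\eta_j\in\D\M$ be bounded in $L^p$, with $|\eta_j|^p=c_jJ_{\tilde o_j}$. Along a subsequence, one of the following holds.
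\begin{enumerate}
\item The points $\tilde o_j$ are bounded. Then $\xi-\eta_j$ is uniformly bounded, while $|\xi_j|^p$ concentrates at a point.
\item The points $\tilde o_j$ converge to a point at infinity. Then $\xi+\xi_j-\eta_j\to\xi$ almost everywhere, and Fatou's lemma applies.
\end{enumerate}
In both cases $\liminf\|\xi+\xi_j-\eta_j\|_p\ge1$. This proves the claim. Hence the best constant in \eqref{WZ} is at most $2(2^{1/n}-1)$.
\end{proof}

\section{The scalar Sobolev inequality}

\begin{proof}[Proof of Theorem \ref{thm4}]
Put $\mathfrak d(u)=E(u)-\|u\|_q^2$, and let $\mathfrak D(u)$ be the distance from $u$ to the set of optimizers in the norm $\sqrt E$. By stereographic projection, the claim is $\mathfrak D(u)^2\le55\,n\,\mathfrak d(u)$ for $u\in H^1(\Sp^n)$.

First let $u$ be smooth and positive with $\|u\|_q=1$. For $V=u^{2/(n-2)}$ we have $\Lambda(V)\le E(u)$. By Proposition \ref{propS}, after a conformal transformation $H=H(u^q,1)$ satisfies $H^2\le32\,n\,\mathfrak d(u)$. H\"older's inequality gives
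\[
\int u\ge\Big(\int u^{q/2}\Big)^{\frac{n+2}n}=\Big(1-\frac{H^2}2\Big)^{\frac{n+2}n}.
\]
Comparing $u$ with the constant $\int u$, we obtain
\[
\mathfrak D(u)^2\le E(u)-\Big(\int u\Big)^2\le\mathfrak d(u)+\frac{n+2}nH^2\le54\,n\,\mathfrak d(u).
\]
By density and homogeneity this holds for all $u\ge0$.

In the general case we separate the positive and negative parts, as in \cite{DEFFL}. We may assume $\|u_-\|_q\le\|u_+\|_q$. For fixed $y\ge0$, the function $x\mapsto x+y-(x^{q/2}+y^{q/2})^{2/q}$ is non-decreasing. Its value at $x=y$ is $2(1-2^{-2/n})y\ge\frac2ny$. Therefore
\[
\mathfrak d(u)\ge\mathfrak d(u_+)+\mathfrak d(u_-)+\frac2n\|u_-\|_q^2\ge\mathfrak d(u_+)+\frac2nE(u_-).
\]
By the triangle and Cauchy--Schwarz inequalities,
\[
\mathfrak D(u)^2\le\Big(\sqrt{54\,n\,\mathfrak d(u_+)}+\sqrt{E(u_-)}\Big)^2\le\Big(54n+\frac n2\Big)\mathfrak d(u).\qedhere
\]
\end{proof}

\end{document}
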